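\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\one}{\mathbf{1}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Mb}{\overline{\mathcal{M}}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fS}{\mathfrak{S}}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Spec}{Spec}

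\begin{document}

\title{The motive of $\overline{\mathcal M}_{1,11}$ is finite-dimensional}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove the Kimura--O'Sullivan conjecture for the Chow motive of Ramanujan's cusp form $\Delta$, a motive which is not of abelian type. We deduce the conjecture for $\overline{\mathcal M}_{1,n}$ with $n\leq 12$ and for $\overline{\mathcal M}_{g,n}$ with $g\geq 2$ and $2g+n\leq 15$, and we find all rational higher Chow groups of these stacks over $\overline{\mathbb F}_p$.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Chow rings of moduli spaces of curves have been computed for many small values of $g$ and $n$, usually with the help of a K\"unneth property. With rational coefficients, Canning and Larson \cite{CL} prove the Chow--K\"unneth generation property (CKgP) for $\Mb_{g,n}$ in a range that includes Belorousski's cases $g=1$, $n\leq 10$ \cite{Bel}. With integer coefficients, Newman \cite{New} proves a motivic K\"unneth property for $\M_{1,n}$ with $n\leq 4$ and computes its indecomposable first higher Chow groups. For a smooth proper stack, either property forces the rational motive to be a sum of Tate motives. So both fail for $\Mb_{1,11}$, where the cusp form $\Delta$ gives a holomorphic $11$-form.

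The expected substitute is the conjecture of Kimura and O'Sullivan that every Chow motive is finite-dimensional \cite{Kim}. This property allows one to lift statements from cohomology to Chow groups. The examples in characteristic zero that we know from the literature, such as the recent K3 surfaces of \cite{FF}, are all of abelian type, meaning that they are summands of sums of twisted motives of abelian varieties. The motive of $\Delta$ cannot be reached in this way.

Let $\varepsilon\in\CH^{11}(\Mb_{1,11}\times\Mb_{1,11})$ be the projector attached to the sign character of the symmetric group $\fS_{11}$, and put $S=(\Mb_{1,11},\varepsilon)$. This is Consani and Faber's construction \cite{CF} of the motive of $\Delta$, which was first obtained from Kuga--Sato varieties by Scholl \cite{Sch}. The cohomology of $S$ has dimension $2$, lies in degree $11$, and carries the Galois representation of $\Delta$. Our main result combines Theorem~\ref{relation} and Proposition~\ref{notabelian}.

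\begin{thm}\label{main}
Over any field, we have
\[\Sym^2S\cong\LL^{11}\qquad\text{and}\qquad\Sym^3S=0.\]
In particular, $S$ is finite-dimensional. Explicitly, the relation
\[\varepsilon_{12}\varepsilon_{34}+\varepsilon_{13}\varepsilon_{24}+\varepsilon_{14}\varepsilon_{23}=0\]
holds in $\CH^{22}(\Mb_{1,11}^{\,4})$. Over $\C$, the motive $S$ is not of abelian type.
\end{thm}

The way that $\Delta$ enters the cohomology of $\Mb_{g,n}$ has been studied in \cite{Get,CLP}, and conjectures on the corresponding Chow groups are discussed in \cite[Section 6]{CKPPPS}. Theorem~\ref{main} gives unconditional results on Chow groups. The following statement collects Theorem~\ref{decomposition}, Corollary~\ref{cycles}, and Corollary~\ref{finitefields}.

\begin{thm}\label{applications}
Suppose that $g=1$ and $n\leq 12$, or that $g\geq 2$ and $2g+n\leq 15$. Let $k$ be an algebraically closed field.
\begin{enumerate}
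\item The motive of $\Mb_{g,n}$ is a direct sum of motives $\LL^a$ and $S\otimes\LL^b$. Hence it is finite-dimensional.
\item Numerically trivial cycles on $\Mb_{g,n}$ are smash-nilpotent.
\item Zero-cycles $z,z'$ of degree zero on $\Mb_{1,11}$ satisfy $z\times z'=-z'\times z$.
\item If $k=\overline\F_p$ and $\ell\neq p$, then $\CH^i(\Mb_{g,n})\otimes\Q_\ell\cong H^{2i}(\Mb_{g,n},\Q_\ell(i))$, and $\CH^i(\Mb_{g,n},j)=0$ for all $j>0$.
\end{enumerate}
\end{thm}

Part (2) is Voevodsky's conjecture, part (3) is Voisin's conjecture \cite{Voi1}, and part (4) consists of the conjectures of Tate, Beilinson, and Parshin. By (4), over $\overline\F_p$ the group $\CH(\M_{g,n},1)$ is the kernel of $\CH(\partial\Mb_{g,n})\to\CH(\Mb_{g,n})$. This extends a description given in \cite{New} under the CKgP. When $g=1$ and $n\leq 10$, when $g=2$ and $n\leq 9$, and when $g\geq 3$ and $2g+n\leq 14$, the motive $S$ does not occur and Theorem~\ref{applications} follows from \cite{CL}.

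Here is an outline of the proof. The motive $\Sym^2S$ comes from a family over the surface of unordered pairs $\{E_1,E_2\}$ of elliptic curves. We show that it is enough to prove a K\"unneth property at the generic point of this surface. There we replace $E_1\times E_2$ by its Inose K3 surface
\[y^2=F(x)+ct+d/t,\qquad \deg F=3,\]
whose equation is linear in the parameters. We then study ten unordered points on the universal such surface, in the spirit of Voisin's spreading argument \cite{Voi2} and the decomposition of the diagonal \cite{BlS}. Six parameters are too few for ten points to impose independent conditions. Three applications of Gale duality, followed by a reduction of divisors on hyperelliptic curves, lead to a problem about seven points that do impose independent conditions.

This count is special to weight $12$. We prove nothing about cusp forms of higher weight, and we do not treat torsion.

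\subsection*{Notation}
\begin{itemize}
\item Chow groups and motives have rational coefficients. The ground field is $\C$ unless another is named.
\item Stacks are separated Deligne--Mumford stacks of finite type. Smooth proper ones have Chow motives \cite{Toe}. Varieties are reduced but may be reducible. An affine bundle is a torsor under a vector bundle.
\item Motives $h(X)$ are contravariant, $\LL$ is the Lefschetz motive, and $\phi^t$ is the transpose of $\phi$. The functors $\Sym^k$ and $\wedge^k$ are taken in the category of motives, so they are interchanged on odd cohomology.
\item $\cE^k$ is the $k$-th fiber power of the universal curve $\cE\to\M_{1,1}$.
\item $P_m$ is the space of forms of degree $m$ in $x,z$, and is zero for $m<0$. Setting $z=1$ identifies it with the polynomials of degree at most $m$. A form is monic if this polynomial is. The zero of $z$ is $\infty$.
\end{itemize}

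\section{Motives and K\"unneth Properties}
\subsection{Finite-Dimensional Motives}
A motive is even if one of its exterior powers vanishes, odd if one of its symmetric powers vanishes, and finite-dimensional if it is the sum of an even and an odd motive. We need the following results of \cite{Kim}.
\begin{enumerate}
\item[(K1)] Finite-dimensionality is preserved by sums, summands, and tensor products. It holds for motives of abelian type.
\item[(K2)] A homologically trivial endomorphism of a finite-dimensional motive is nilpotent. So such a motive is zero if its cohomology is, and an endomorphism acting as a nonzero scalar on cohomology is invertible.
\item[(K3)] A morphism from an even motive to an odd motive is smash-nilpotent, that is, one of its tensor powers is zero.
\end{enumerate}

For an elliptic curve $E$, we have $h(E)=\one\oplus h^1\oplus\LL$. The summand $h^1$ is cut out by $\frac12(\Delta^+-\Delta^-)$, where $\Delta^\pm$ is the graph of $\pm1$. This class gives an isomorphism $\LL\cong\Sym^2h^1$, and $\Sym^3h^1=0$. The same is true for relative motives over a smooth base \cite{Kun}. By the Clebsch--Gordan rule, $h(E^m)$ is then a sum of twists of the motives $\wedge^kh^1$ with $k\leq m$.

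\begin{lemma}\label{signpart}
Let $\fS_{k+1}$ act on $E^k=E^{k+1}/E$. The sign part of $h(E^k)$ is the summand $\wedge^kh^1$ of $(h^1)^{\otimes k}$. This also holds over a smooth base.
\end{lemma}
\begin{proof}
Let $V$ be the standard representation of $\fS_{k+1}$. In terms of Schur functors,
\[h(E^k)=\bigoplus_j\Sym^j(h^1\otimes V)=\bigoplus_\lambda \mathbb S_\lambda h^1\otimes \mathbb S_\lambda V,\]
where $\lambda$ has at most two columns. Each such $\mathbb S_\lambda h^1$ has nonzero cohomology. The term $\wedge^kh^1\otimes\wedge^kV$ lies in the sign part and has cohomology of dimension $k+1$. No other term contributes, because the sign character occurs exactly $k+1$ times in $H^*(E^k)=\wedge^*V\otimes\wedge^*V$.
\end{proof}

\subsection{The Chow--K\"unneth Generation Property}\label{secCKgP}
Let a finite group act on a stack $Z$, and let $\chi$ be a character with values $\pm1$. We say that $(Z,\chi)$ has the CKgP if
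\[\CH(Z)^\chi\otimes\CH(T)\to\CH(Z\times T)^\chi\]
is surjective for all $T$. For the trivial group, this is the property used in \cite{BS,CL}.

For a regular function $f$ on $Z$, we write $(Z,\sqrt f)$ for the double cover $s^2=f$ together with the nontrivial character of its involution. The involution fixes the locus $f=0$. So the CKgP for $(Z,\sqrt f)$ depends only on the open set $f\neq0$, and on $f$ modulo squares of units there.

\begin{lemma}\label{CKgP}
The following hold, also in the presence of a character.
\begin{enumerate}
\item The CKgP passes to open substacks. It holds for $Z$ if it holds for each stratum of a stratification of $Z$.
\item The CKgP passes to the image of a proper morphism.
\item If $Z'\to Z$ is an affine bundle, a projective bundle, or a $\Gm$-torsor, then $Z'$ has the CKgP if and only if $Z$ does.
\end{enumerate}
\end{lemma}
\begin{proof}
Use the localization sequence, the surjectivity of proper pushforward, homotopy invariance, and the projective bundle formula. For a $\Gm$-torsor, $\CH(Z'\times T)$ is the cokernel of the nilpotent operator $c_1$ on $\CH(Z\times T)$.
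\end{proof}
We use this lemma throughout without comment.

More generally, let $\mathcal C$ be a collection of motives. We say that $Z$ is \emph{generated by} $\mathcal C$ if each $\CH(Z\times T)$ is spanned by classes $\Gamma_*p_*\xi$, where $(Y,p)\in\mathcal C$, $\Gamma\in\CH(Y\times Z)$, and $\xi\in\CH(Y\times T)$. The CKgP is generation by $\one$. Parts (1) and (2) of the lemma, and the passage from $Z$ to $Z'$ in (3), hold for this notion with the same proofs. It is also preserved by taking the product with a stack that has the CKgP.

Suppose $Z$ is generated by $\mathcal C$ and is closed in a smooth proper stack $Y'$. By definition, any correspondence into $Y'$ that is supported on $Z$ then factors through a finite sum of twists of members of $\mathcal C$.

\section{Gale Duality}
In this section, we compare the double cover attached to a linear system of binary forms with the one attached to its orthogonal complement. This is a geometric form of Poisson summation for a quadratic character. Both covers are related to one family of quadrics, an idea that goes back at least to Terasoma \cite{Ter}.

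For a nonzero $H\in P_m$, put $R_a(H)=H^0(V(H),\OO(a))$. The residue pairing
\[\langle f,g\rangle_H=\sum_{H=0}\Res\frac{fg\,(z\,dx-x\,dz)}{H}\]
is a perfect pairing between $R_a(H)$ and $R_{m-2-a}(H)$. By Serre duality,
\begin{equation}\label{perp}
\text{the images of $P_a$ and $P_{m-2-a}$ are orthogonal complements.}
\end{equation}
Write $H=\prod(z_ix-x_iz)$ and define $\Nm_H(f)=\prod f(x_i,z_i)$ for $f\in R_a(H)$. For a form $f$ this is a resultant, so $\Nm_H(f)=\pm\Nm_f(H)$.

Suppose $m\geq2$ and $a$ are even, and put $b=(m-2-a)/2$. Each $f\in R_a(H)$ gives a quadratic form $y\mapsto\langle f,y^2\rangle_H$ on $R_b(H)$. Its discriminant is the determinant of multiplication by $f$ from $R_b(H)$ to $R_{a+b}(H)=R_b(H)^\vee$. On $P_m\setminus0$, line bundles are trivial and units are constant. So in any family, this discriminant is a constant multiple of $\Nm_H(f)$.

\begin{lemma}\label{quadric}
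Let $Q\to B$ be the smooth quadric bundle of a quadratic form of even rank, and let $\widetilde B\to B$ be the double cover of rulings, given by the square root of the discriminant.
\begin{enumerate}
\item There is a canonical surjection from $\CH(Q\times T)$ to the anti-invariant part of $\CH(\widetilde B\times T)$, compatible with exterior products.
\item If $\widetilde B$ has the CKgP, then so does $Q$.
\end{enumerate}
\end{lemma}
\begin{proof}
The maximal isotropic subspaces form a smooth proper family over $\widetilde B$. Divide the top Chern class of its relative tangent bundle by its degree on a fiber, multiply by the universal subspace, and push forward. This gives a relative correspondence $\Gamma$ from $\widetilde B$ to $Q$, which on each fiber is the class of a ruling. The composite $\Gamma^t\Gamma$ has codimension zero, so it can be computed on fibers. It acts as $\pm1$ on the anti-invariant part, and this proves (1).

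Over $\widetilde B$, the powers of the hyperplane class and $\Gamma$ span the Chow groups of the fiber of $Q$ over any field-valued point. Now (2) follows by noetherian induction.
\end{proof}

\begin{lemma}\label{Gale}
Let $H$ be a family of squarefree forms of even degree $m\geq2$ over a variety $B$. Let $a$ be even, let $\rho:L\to R_a(H)$ be a map of vector bundles, and let $L^\perp\subseteq R_{m-2-a}(H)$ be the closed subvariety orthogonal to its image. If $(L^\perp,\sqrt{\Nm_H})$ has the CKgP, then so does $(L,\sqrt{\Nm_H\rho})$. In particular, the conclusion holds if $\rho$ is surjective.
\end{lemma}
\begin{proof}
Let $B'\to B$ be the cover that orders the roots of $H$. The pullback $\cY$ of $R_b(H)$ to $B'$ is a sum of $m$ line bundles, so $G=\mu_2^m\rtimes\fS_m$ acts on it. Let $\chi$ be the character that is the product on $\mu_2^m$ and is trivial on $\fS_m$. Put
\[Z=\{y\in\cY: y^2\in L^\perp\},\qquad \mathcal Q=\{(l,y)\in L\times_B\cY:\langle\rho(l),y^2\rangle_H=0\}.\]

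Where $\Nm_H\neq0$, the map $Z\to L^\perp$ is a $G$-torsor, and $\Nm_H(y)$ transforms by $\chi$. The rest of $Z$ is a union of fixed loci of reflections in $\mu_2^m$. So $(Z,\chi)$ has the CKgP by hypothesis. The Chow groups of $(\cY\setminus Z)\times T$ are pulled back from $B'\times T$, so they have no $\chi$-part. Since $\mathcal Q$ is a vector bundle over $Z$ and over $\cY\setminus Z$, the pair $(\mathcal Q,\chi)$ has the CKgP.

The open set of $\mathcal Q$ where $y\neq0$ and $\Nm_H\rho(l)\neq0$ is a $\Gm$-torsor over a smooth quadric bundle. Its cover of rulings is the pullback to $B'$ of the cover $s^2=\Nm_H\rho(l)$ of $L$. The reflections exchange the rulings, and $\fS_m$ acts only through $B'$. We conclude by taking $\chi$-parts in Lemma~\ref{quadric}(1).
\end{proof}

The next version allows multiple roots and one extra linear condition.

\begin{lemma}\label{Gale2}
Let $B$ have the CKgP, and let $H$ be a family of nonzero forms of even degree $m\geq2$ over $B$. Let $a$ be even, and let $\rho:L\to R_a(H)$ and $\lambda:L\to\OO_B$ be maps of vector bundles. Let $L^\circ\subseteq L$ be an open set on which $\Nm_H\rho\neq0$. Suppose that the following have the CKgP:
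\begin{enumerate}
\item[(a)] the pair $(L^\circ,\sqrt{\Nm_H\rho})$;
\item[(b)] the locus in $B$ where $\lambda$ is the zero functional;
\item[(c)] the variety $V$ of $(y,\beta)\in R_b(H)\times\Gm$ with $\langle\rho(-),y^2\rangle_H=\beta\lambda$.
\end{enumerate}
Then $(L^\circ\cap\ker\lambda,\sqrt{\Nm_H\rho})$ has the CKgP.
\end{lemma}
\begin{proof}
Put $\cY=R_b(H)\setminus0$ and $q=\langle\rho(l),y^2\rangle_H$. Let
\[\mathcal H=\{\alpha q=\beta\lambda\}\subseteq L^\circ\times_B\cY\times\bP^1,\]
where $[\alpha:\beta]$ is the coordinate on $\bP^1$. The part $\alpha=0$ is open in a vector bundle over $\ker\lambda$, which has the CKgP by (b). The part $\beta=0$ is a $\Gm$-torsor over a smooth quadric bundle on $L^\circ$, which has the CKgP by (a) and Lemma~\ref{quadric}(2). The rest maps to $\cY\times\Gm$. It is open in a vector bundle over $V$, and likewise over the complement of $V$. So $\mathcal H$ has the CKgP.

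Let $Z\subseteq L^\circ\times_B\cY$ be the locus $q=\lambda=0$. On $\mathcal H$ we have $(q,\lambda)=\sigma\cdot(\beta,\alpha)$ for a section $\sigma$ of $\OO(-1)$, whose zero locus is $Z\times\bP^1$. Intersecting with this pseudo-divisor and pushing forward gives a map $\CH(\mathcal H\times T)\to\CH(Z\times T)$. It is surjective, because it sends $\xi\times[\bP^1]$ to $-\xi$. So $Z$ has the CKgP. Finally, $Z$ is a $\Gm$-torsor over a smooth quadric bundle on $L^\circ\cap\ker\lambda$, and Lemma~\ref{quadric}(1) applies.
\end{proof}

\section{Ten Points on the Inose Surface}
Let $\mathcal Z$ be the variety of tuples $(U,t,F,c,d)$, where $U\in\C[x]$ is monic and squarefree of degree $10$, $t$ is a unit of $\C[x]/(U)$, $F$ is a polynomial of degree at most $3$, and $c,d\in\C$. In this section, we prove the following.

\begin{thm}\label{tenpoints}
The pair $(\mathcal Z,\sqrt{\Nm_U(F+ct+d/t)})$ has the CKgP.
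\end{thm}

We reduce the theorem to the next proposition, whose proof is postponed to Section~\ref{secconic}.

\begin{prop}\label{conic}
Fix integers $n\geq6$ and $\delta\leq3$, and nonzero $f,u,E\in\C[x]$. Assume that $f$ is squarefree and prime to $u$, that $\deg(fu)\leq2$ and $\deg(u^2E)\leq4$, and that $fuE$ has at most two distinct roots. Let $\Lambda$ be the space of multiples of $f$ of degree at most $\delta$.

Consider tuples $(a,\beta,v,W,y)$, where $a\in\Lambda$, $\beta\in\Gm$, $v$ is monic of degree $n$, $W$ is prime to $v$ and has degree at most $n-2$, and $y\in\C[x]/(uv)$. Write $\overline W$ for an inverse of $W$ modulo $v$. Then the variety defined by
\[y^2\equiv a+\beta u^2E\overline W\pmod{uv}\]
has the CKgP.
\end{prop}

\subsection{The First Duality}
Apply Lemma~\ref{Gale} over the variety of pairs $(U,t)$, with $\rho(F,c,d)=F+ct+d/t$. Here we identify each $R_a(U)$ with $\C[x]/(U)$. By \eqref{perp}, an element $h$ lies in $L^\perp$ exactly when $h$ is represented by a polynomial of degree at most $5$, and $p=ht$ and $v=h/t$ are represented by polynomials of degree at most $8$.

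We may assume that $h$ is prime to $U$. Then giving $t$ is the same as giving $p$ and $v$ with $pv-h^2=UW$ for some $W$ of degree at most $6$. Let $H\in P_6$ be the form corresponding to $h$, so that $z\mid H$.

Define $\mathcal K$ to be the variety of solutions of
\[pv-UW=c\,z^4H^2,\]
where $H\in P_6$ is a nonzero multiple of $z$, $U\in P_{10}$ is prime to $H$, $p,v\in P_8$, $W\in P_6$, and $c\in\Gm$ is a new variable. The open set of $\mathcal K$ where $U$ is squarefree is the product of the variety just found with $\Gm^2$, which records $c$ and the leading coefficient of $U$. Rescaling $U$ multiplies $\Nm_H(U)$ by a square. So it suffices to show that $(\mathcal K,\sqrt{\Nm_H(U)})$ has the CKgP.

\subsection{The Second Duality}
Put $D=z^4H^2$. Since $U$ is prime to $D$, we have $v\neq0$. Let $g$ be the monic greatest common divisor of the forms $v$ and $W$, and let $\gamma$ be its degree. Write
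\[(v,W,D)=g\cdot(v_1,W_1,D_1),\qquad H=H_0H_1^2,\]
where $H_1$ is monic and $H_0$ is squarefree of even degree $m$. Stratify $\mathcal K$ by $m$, $\gamma$, and the orders of $g$ and $H_1$ at $\infty$. Recording all these forms replaces each stratum by a finite cover. The function becomes $\Nm_{H_0}(U)$ up to squares, and the equation becomes
\begin{equation}\label{row}
pv_1-UW_1=cD_1.
\end{equation}

A common zero of $v_1$ and $D_1$ would be a zero of $UW_1$, so $v_1$ is prime to $W_1D_1$. Let $B$ be the variety of tuples $(H_0,H_1,g,v_1,W_1)$ of the given type with $g\mid D$ and $v_1$ prime to $W_1D_1$. The solutions $(U,p,c)$ of \eqref{row} form a vector bundle $L$ on $B$. It fits into an exact sequence
\[0\to P_{2+\gamma}\otimes\OO_B\to L\xrightarrow{c}\OO_B\to0,\]
where $q\in P_{2+\gamma}$ maps to $(qv_1,qW_1,0)$. This includes the case $W=0$, where $\gamma=8$. Our stratum is open in $L$.

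If we also fix the multiplicities of all roots in $H$ and $g$, then $(H_0,H_1,g)$ varies in an open subset of an affine space. We use this finer stratification in the first two cases below.

\emph{Case 1: $m=0$.} The double cover is trivial and $B$ is open in an affine space, so the CKgP holds.

\emph{Case 2: $m>0$ and $H_0\mid v_1$.} Then $H_0$ is prime to $D_1$, so each root of $H_0$ has the same multiplicity in $g$ as in $D$. Since $2m\leq\gamma\leq8-m$, we get $m=2$ and $\gamma\leq 6$. Also $z\nmid H_0$, as otherwise $\gamma\geq8$. The forms $v_1/H_0$ and $W_1$ vary in an open subset of a vector space, and by \eqref{row} the function is $\Nm_{H_0}(D_1W_1)$ up to squares.

If $\gamma\leq5$, the map $W_1\mapsto D_1W_1\bmod H_0$ is surjective, and Lemma~\ref{Gale} applies. If $\gamma=6$, then $W_1$ is constant. As $z\mid H_1$, the form $D_1$ has at most one finite root $r$. The cover is then trivial or given by $s^2=H_0(r)$, with $H_0$ scaled to be monic. In the latter case we solve for the constant term of $H_0$, so the cover is open in an affine space.

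\emph{Case 3: $m>0$ and $H_0\nmid v_1$.} Apply Lemma~\ref{Gale} to $\rho(U,p,c)=U\bmod H_0$. Let $\theta\in L^\perp$ be invertible. It is orthogonal to all $qv_1$, so \eqref{perp} shows that $\theta v_1$ is the restriction of a unique nonzero form $u\in P_{m-4-\gamma}$. If $m-4-\gamma<0$, there is no such $\theta$ and we are done. This leaves
\[(m,\gamma)=(6,0),\ (6,1),\ (6,2),\ (4,0).\]

In these cases $v_1$ is prime to $H_0$. Indeed, if $\gamma\leq1$ then $H_0\mid D_1$, and if $\gamma=2$ then $u$ is a nonzero constant. So $\theta=u/v_1$. The residue theorem and \eqref{row} give
\[\langle u/v_1,U\rangle_{H_0}=-\langle u/H_0,U\rangle_{v_1}=c\,\langle u/H_0,D_1/W_1\rangle_{v_1}.\]
It remains to prove the CKgP for
\begin{equation}\label{Kprime}
\Bigl(\bigl\{\langle u/H_0,D_1/W_1\rangle_{v_1}=0\bigr\},\ \sqrt{\Nm_{H_0}(uv_1)}\Bigr).
\end{equation}

\subsection{The Third Duality}
Let $\ell$ and $\ell'$ denote distinct linear forms of the shape $x-rz$. The remaining strata are listed in the table below. In each row $H_0=fh$ and $D_1=Eh^2$. The forms $f$ and $E$ depend only on $\ell$ and $\ell'$, and $h$ now denotes a form varying in an open subset of $P_\eta$. The last column is explained below.

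\begin{center}
\begin{tabular}{c|c|c|c|c|c|c}
$g$ & $H$ & $f$ & $E$ & $\eta$ & $\deg u$ & $\delta$\\ \hline
$1$ & $zh$ & $z$ & $z^6$ & $5$ & $2$ & $3$\\
$z$ & $zh$ & $z$ & $z^5$ & $5$ & $1$ & $1$\\
$\ell$ & $z\ell h$ & $z\ell$ & $z^6\ell$ & $4$ & $1$ & $3$\\
$z^2$ & $zh$ & $z$ & $z^4$ & $5$ & $0$ & $-1$\\
$z\ell$ & $z\ell h$ & $z\ell$ & $z^5\ell$ & $4$ & $0$ & $1$\\
$\ell\ell'$ & $z\ell\ell'h$ & $z\ell\ell'$ & $z^6\ell\ell'$ & $3$ & $0$ & $3$\\
$\ell^2$ & $z\ell h$ & $z\ell$ & $z^6$ & $4$ & $0$ & $1$\\
$1$ & $z\ell^2h$ & $z$ & $z^6\ell^4$ & $3$ & $0$ & $3$\\
$1$ & $z^2h$ & $1$ & $z^8$ & $4$ & $0$ & $2$
\end{tabular}
\end{center}

Where the function in \eqref{Kprime} is nonzero, $uv_1$ is prime to $fz$. In the last row, this is because $u$ is constant and $z\mid D_1$. Let $B$ now be the variety of tuples $(\ell,\ell',u,v_1,W_1)$ such that $uv_1$ is prime to $fz$ and $v_1$ is prime to $W_1$, where we omit $\ell$ or $\ell'$ if it does not occur. It is open in an affine space.

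We apply Lemma~\ref{Gale2} to the form $uv_1$, which has even degree $m+4-2\gamma$, and to
\[L=B\times P_\eta,\qquad\rho(h)=fh,\qquad\lambda(h)=\langle h,uE/(fW_1)\rangle_{v_1}.\]
Let $L^\circ$ be the set where $fh$ is squarefree and prime to $uv_1$. The part of \eqref{Kprime} where the function is nonzero is open in $L^\circ\cap\ker\lambda$, with the same double cover. So it suffices to verify (a), (b), and (c).

For (a), hold everything fixed except $v_1\in P_{8-\gamma}$. The map $v_1\mapsto uv_1\bmod fh$ is surjective, so Lemma~\ref{Gale} applies.

For (b) and (c), set $z=1$ and regard all forms as polynomials. Put $n=8-\gamma$ and $\delta=\deg f+\deg u+n-2-\eta$. This is the number in the table. By \eqref{perp}, the locus in (b) is given by
\begin{equation}\label{conditionb}
uE\equiv a_1W_1\pmod{v_1}
\end{equation}
for a multiple $a_1$ of $f$ of degree at most $\delta-\deg u$. We also have $\lambda(h)=\langle h,u\cdot uE/(fW_1)\rangle_{uv_1}$. So \eqref{perp}, after multiplication by $f$, shows that the variety in (c) is given by
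\begin{equation}\label{conditionc}
(fy)^2\equiv a+\beta u^2E\overline W_1\pmod{uv_1}
\end{equation}
for a multiple $a$ of $f$ of degree at most $\delta$. Both $a_1$ and $a$ are unique.

In every row, $\ell$, $\ell'$, and $u$ have at most two roots among them. Stratify by coincidences of these roots and order them. An affine substitution in $x$, depending algebraically on the roots, moves them to fixed positions. Constant factors in $u$ and $E$ can be absorbed into $a_1$ or $\beta$. So, up to a product with an open subset of an affine space, we may assume that $f,u,E$ are fixed and that $v_1$ is monic. They satisfy the hypotheses of Proposition~\ref{conic}, and \eqref{conditionc} is an open subset of the variety in that proposition. This gives (c).

For (b), write \eqref{conditionb} as an identity $uE-a_1W_1=v_1v_2$ in $P_{n+1}$, with $a_1\in P_3$ and $v_2\in P_1$, and drop the open conditions on $v_1\in P_n$. If $v_2=0$, then $v_1$ is free and $(a_1,W_1)$ varies in finitely many copies of $\Gm$. Otherwise $v_1$ is determined, and the only condition is that $a_1W_1=uE$ at the zero $r$ of $v_2$. If $a_1(r)\neq0$, this is a nontrivial affine-linear condition on $W_1$. If $a_1(r)=0$, then $r$ is one of the finitely many zeros of $uE$, and $W_1$ is free. Each of these strata has the CKgP. This completes the proof of Theorem~\ref{tenpoints}. \qed

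\section{$\Mb_{1,11}$}
In this section, we deduce Theorem~\ref{main} from Theorem~\ref{tenpoints}. Put
\[\cW=\Mb_{1,11}\times\Mb_{1,11},\qquad\cW^\circ=\M_{1,11}\times\M_{1,11}.\]
Let $\pi=\frac12(\varepsilon_{13}\varepsilon_{24}+\varepsilon_{14}\varepsilon_{23})$, so that $\Sym^2S=(\cW,\pi)$. The two $j$-invariants give a map $\cW^\circ\to\bA^2$.

\subsection{The Inose Surface}
Let $K=\C(F,c,d)$ be the function field of the six coefficients, and let $X^\circ$ be the surface $y^2=F(x)+ct+d/t$ over $K$. The Weierstrass equation $(ty)^2=t(ct^2+Ft+d)$ defines an elliptic K3 surface $x:X\to\bP^1$ containing $X^\circ$. The complement of $X^\circ$ consists of two sections and the singular fiber over $\infty$. Inversion on the fibers is the involution $\iota:y\mapsto-y$.

Translate $x$ so that $F=f_3(x^3+px+q)$. Over $\overline K$, we can rescale the equation to
\[y^2=x^3-3\alpha x-2\beta+t+1/t,\qquad-27\alpha^3=\frac{f_3^2p^3}{cd},\quad4\beta^2=\frac{f_3^2q^2}{cd}.\]
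Define $J_1,J_2$ by $J_1J_2=\alpha^3$ and $(1-J_1)(1-J_2)=\beta^2$. They are algebraically independent, and $K_0=\C(J_1+J_2,J_1J_2)$ is a subfield of $K$. Let $E_i$ be an elliptic curve over $\overline K$ with $j$-invariant $1728J_i$, and put $A=E_1\times E_2$.

A theorem of Inose says that replacing $t$ by $t^2$ in the last equation gives a surface birational to $A/\pm1$; see \cite{Ino}, \cite{Shi}, and \cite[Section 2]{KU}. So there is a morphism $\varphi:\widehat A\to X_{\overline K}$ of degree $4$, where $\widehat A$ is obtained from $A$ by blowing up points.

\begin{lemma}\label{phi}
There is a morphism $\phi:h(X_{\overline K})\to h^1(E_1)\otimes h^1(E_2)$ with the following properties.
\begin{enumerate}
\item We have $\phi\phi^t=4$, and any morphism with this property agrees with $\pm\phi$ on cohomology.
\item We have $\phi\iota=-\phi$.
\item If $R$ is a section or a component of a singular fiber of $X_{\overline K}$, then $\phi$ kills every class supported on $R\times T$.
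\end{enumerate}
\end{lemma}
\begin{proof}
The curves in (3) are rational and their union is connected. So all their points have the same class $o$. Following \cite{KMP}, let $\mathfrak t$ be the summand of $h(X_{\overline K})$ cut out by
\[\Delta_X-o\times X-X\times o-\sum D_i\times D_i^\vee,\]
where $D_i$ and $D_i^\vee$ are dual bases of $\CH^1(X_{\overline K})$. This projector kills the classes in (3). Let $\phi$ be the composite
\[h(X_{\overline K})\to\mathfrak t\xrightarrow{\varphi^*}h(\widehat A)\to h^1(E_1)\otimes h^1(E_2).\]

Since $X$ has trivial Picard variety, there are no nonzero maps to $\mathfrak t$ from $\one$, $h^1(E_i)$, or $\LL$. Dually, there are none from $\mathfrak t$ to $h^1(E_i)\otimes\LL$ or $\LL^2$. The motive of the rational surface $X/\iota$ is a sum of such motives, so $\mathfrak t$ has no $\iota$-invariant part. This gives (2).

The complement of $h^1(E_1)\otimes h^1(E_2)$ in $h(\widehat A)$ is also a sum of such motives. So $\phi^t\phi=\varphi_*\varphi^*=4$ on $\mathfrak t$. Embed $\overline K$ abstractly in $\C$. The $E_i$ are not isogenous and have no complex multiplication, so the Hodge structure $H^1(E_1)\otimes H^1(E_2)$ is simple with endomorphism ring $\Q$. The idempotent $\frac14\phi\phi^t$ is nonzero on it. Hence this idempotent is the identity on cohomology, and then on the motive by (K2). The same facts show that $\phi$ spans the Hodge morphisms from $H^2(X)$ to $H^1(E_1)\otimes H^1(E_2)$. This gives (1).
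\end{proof}

\subsection{The Generic Fiber}
The group $\fS_{11}\times\fS_{11}$ acts on $A^{10}=E_1^{10}\times E_2^{10}$. Let $\pi'$ be the projector for the product of the two sign characters. By Lemma~\ref{signpart}, it cuts out
\[N=\wedge^{10}h^1(E_1)\otimes\wedge^{10}h^1(E_2).\]
Define $\Phi=\pi'\circ\phi^{\otimes10}:h(X_{\overline K}^{10})\to N$, so that $\Phi\Phi^t=4^{10}$.

Let $\chi$ be the character of $\mu_2^{10}\rtimes\fS_{10}$ used in Lemma~\ref{Gale}. This group acts on $X^{10}$ through $\iota$ and permutations. The morphism $\Phi$ factors through the $\chi$-part, by Lemma~\ref{phi}(2) and because the diagonal $\fS_{10}$ acts trivially on $N$. Let $\mathcal U\subseteq(X^\circ)^{10}$ be the set of tuples with distinct $x$-coordinates.

\begin{lemma}\label{kills}
The morphism $\Phi$ kills every class supported on $(X^{10}\setminus\mathcal U)_{\overline K}\times T$.
\end{lemma}
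\begin{proof}
By Lemma~\ref{phi}(3) and symmetry, we need only consider classes supported on $(X\times_{\bP^1}X)\times T'$, where $T'=X^8\times T$. We may assume that such a class is symmetric in the first two factors and anti-invariant under $\iota$ in each of them.

Let $C\subseteq\bA^1$ be the set of smooth fibers. Over $C$, these conditions cut out the relative motive $\Sym^2h^1\cong\LL$. Also, every class on $C\times T'$ is pulled back from $T'$. So our class is $(\Delta^+-\Delta^-)\times\xi$ with $\xi\in\CH(T')$, plus classes supported on singular fibers. The latter are killed by Lemma~\ref{phi}(3).

Here $\Delta^+$ is the diagonal of $X$ and $\Delta^-$ is the graph of $\iota$. By Lemma~\ref{phi}, their images under $\phi\otimes\phi$ are $\pm4\,p_1\times p_2$, where $p_i\in\CH^1(E_i\times E_i)$ is the projector onto $h^1(E_i)$. The class $p_1$ is fixed by exchanging its two factors. This exchange is a transposition in the first copy of $\fS_{11}$, so $\pi'$ kills the resulting class.
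\end{proof}

\begin{prop}\label{generic}
For every $\xi\in\pi\CH(\cW\times T)$, there is a curve $D\subseteq\bA^2$ such that $\xi$ restricts to a sum of exterior products on $(\cW^\circ\setminus\cW^\circ_D)\times T$.
\end{prop}
\begin{proof}
Choose a finite Galois extension $K'/K$ over which $E_1$, $E_2$, and $\phi$ are defined, and over which every conjugate of the unordered pair $\{E_1,E_2\}$ is isomorphic to it. Let $G$ be the group of automorphisms of $A_{K'}$ that cover an element of $\operatorname{Gal}(K'/K)$, respect the group law, and preserve or exchange the two factors. It is an extension of $\operatorname{Gal}(K'/K)$ by $\{\pm1\}^2$. The stack $[A_{K'}^{10}/G]$ is the fiber of
\[[(\cE^{10}\times\cE^{10})/\fS_2]\to\bA^2/\fS_2\]
over $\Spec K$.

By Lemma~\ref{phi}(1), each $G$-conjugate of $\phi$ agrees with $\pm\phi$ on cohomology. Since $10$ is even, each conjugate of $\Phi$ agrees with $\Phi$ on cohomology. Let $\overline\Phi$ be their average. By (K2), $\overline\Phi\,\overline\Phi{}^t$ is invertible. So $\overline\Phi$ induces a surjection
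\[\CH(X^{10}\times T)^\chi\to\pi'\CH(A_{K'}^{10}\times T)^G.\]
By Lemma~\ref{kills}, this factors through $\CH(\mathcal U\times T)^\chi$. Now $\mathcal U/\ker\chi$ is the fiber over $K$ of the double cover in Theorem~\ref{tenpoints}. So the target is spanned by exterior products.

The class $\xi$ descends to $[\cW/\fS_2]\times T$. The fiber of $[\cW^\circ/\fS_2]$ over $K$ is open in $[A_{K'}^{10}/G]$, so $\xi$ is a sum of exterior products there. Spread this identity out over a smooth $K_0$-variety with function field $K$, restrict to a closed point, and push forward to $K_0$. We get an identity of the same kind at the generic point of $\bA^2/\fS_2$, and it holds outside a curve.
\end{proof}

\subsection{Cycles Supported Over a Curve}
\begin{lemma}\label{boundary}
The projector $\varepsilon$ kills every class supported on $\partial\Mb_{1,11}\times T$. So $\pi$ kills every class supported on $(\cW\setminus\cW^\circ)\times T$.
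\end{lemma}
\begin{proof}
By localization, it suffices to find for each boundary stratum an odd permutation that preserves it and acts trivially on the Chow groups of its product with $T$. If a rational component carries two markings, we take their transposition, using that $\M_{0,m}$ is open in an affine space. Otherwise the stratum is a point, given by a cycle of eleven rational curves with one marking on each. A reflection of the cycle is a product of five transpositions.
\end{proof}

The next proof uses that the base has dimension two. Cycles supported over a curve intersect one another over finitely many points, and single fibers are of abelian type.

\begin{prop}\label{abelian}
The motive $\Sym^2S$ is of abelian type.
\end{prop}
\begin{proof}
Apply Proposition~\ref{generic} with $T=\cW$ and $\xi=\pi$, and enlarge $D$ to be symmetric. Let $C^\circ$ be the normalization of the preimage of $D$ in the product of modular curves $Y(3)\times Y(3)$, and let $C$ be its smooth completion. It carries two semistable elliptic surfaces, whose singular fibers have at least three components.

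The fiber product over $C$ of ten copies of each surface is a toroidal embedding without self-intersection. Its boundary strata are products of tori and abelian varieties. By \cite{KKMS}, it has a projective toroidal resolution $\cW'\to C$, which is unchanged over $C^\circ$ and whose boundary strata are torus torsors over the old ones. So every fiber of $\cW'\to C$ is generated by the motives of abelian varieties.

The open set $\cW^\circ\times_{\M_{1,1}^2}C^\circ$ of $\cW'$ maps finitely onto $\cW^\circ_D$. Compactify this open set to a smooth proper stack with morphisms $p$ to $\cW'$ and $q$ to $\cW$, and put $\Gamma=q_*p^*$. Every class on $\cW^\circ\times T$ supported over $D$ is the restriction of a class in the image of $\Gamma$. By Proposition~\ref{generic} and Lemma~\ref{boundary}, we get
\[\pi=\pi\Gamma\Psi+\Theta,\]
where $\Psi$ is a correspondence from $\cW$ to $\cW'$ and $\Theta$ factors through a sum of Tate motives. Since $\pi=\pi^t\pi$, it follows that
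\begin{equation}\label{square}
\pi=\Psi^t(\Gamma^t\pi\Gamma)\Psi+\Theta',
\end{equation}
where $\Theta'$ also factors through a sum of Tate motives.

Remove finitely many points from $\M_{1,1}^2$, so that the reduced preimage of $D$ becomes smooth and its normal bundle has zero first Chern class. Over this open set, $\cW\to\Mb_{1,1}^2$ is smooth. There, the inclusion $i$ of the part of $\cW$ over $D$ is the inclusion of a smooth divisor, and $i^*i_*=0$. Classes in the image of $\pi\Gamma$ lie in the image of $i_*$, and $q$ factors through $i$.

Hence $\Gamma^t\pi\Gamma$ is supported on $\cW'\times Z$, where $Z$ is a finite union of fibers of $\cW'\to C$. By Section~\ref{secCKgP}, it factors through a motive of abelian type. By \eqref{square}, so does the identity of $\Sym^2S$.
\end{proof}

\begin{thm}\label{relation}
Over any field, $\varepsilon_{12}\varepsilon_{34}+\varepsilon_{13}\varepsilon_{24}+\varepsilon_{14}\varepsilon_{23}=0$. Moreover, $\Sym^2S\cong\LL^{11}$ and $\Sym^3S=0$.
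\end{thm}
\begin{proof}
The cycle $\varepsilon$ defines a morphism $\epsilon:\LL^{11}\to\Sym^2S$. The number $\epsilon^t\epsilon$ is the Euler characteristic of $S$, which is $-2$. So $-\frac12\epsilon\epsilon^t=-\frac12\varepsilon_{12}\varepsilon_{34}$ splits off a copy of $\LL^{11}$. The cohomology of $\Sym^2S$ is one-dimensional, so the complement has no cohomology. Over $\C$, it is zero by Proposition~\ref{abelian}, (K1), and (K2). This is the stated relation.

Rational Chow groups inject under field extensions, so the relation holds over $\Q$. As $\Mb_{1,11}$ is smooth and proper over $\mathbb Z$, it specializes to every $\F_p$. So the relation, and with it the isomorphism $\Sym^2S\cong\LL^{11}$, holds over every field.

On $S^{\otimes3}$, let $e_{12}$, $e_{23}$, and $e_{123}$ be the symmetrizers of the indicated factors. The formula $-\frac12\epsilon\epsilon^t$ for the first two gives $e_{12}e_{23}e_{12}=\frac14e_{12}$. Multiplying by $e_{123}$ gives $e_{123}=\frac14e_{123}$, so $e_{123}=0$.
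\end{proof}

The last assertion of Theorem~\ref{main} is well known, and we include the argument.

\begin{prop}\label{notabelian}
Over $\C$, the motive $S$ is not of abelian type.
\end{prop}
\begin{proof}
If it were, then by specialization it would be of abelian type over a number field. The $\ell$-adic monodromy Lie algebra of $S$ would be a quotient of that of some abelian variety $A$, which lies in $\operatorname{End}H^1(A)$. So its Hodge--Tate weights would lie in $\{0,\pm1\}$. But this Lie algebra is $\mathfrak{gl}_2$ \cite{Ser}, with weights $0$ and $\pm11$.
\end{proof}

\section{The Motive of $\Mb_{g,n}$}
In this section, $(g,n)$ is as in Theorem~\ref{applications}. We use that $\M_{h,m}$ has the CKgP if $h=0$, if $h=1,2$ and $m\leq10$, and if $h\geq3$ and $2h+m\leq15$. This is proved in \cite{CL} for $h\leq6$ and in \cite{CLP} for $h=7$.

\begin{lemma}\label{open}
For $m\leq11$, the stack $\cE^m$ is generated by $\{\one,S\}$. The stack $\M_{2,11}$ has the CKgP.
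\end{lemma}
\begin{proof}
For $k\leq9$, the stack $\cE^k$ is stratified by copies of $\M_{1,r}$ with $r\leq10$, so it has the CKgP. This accounts for the summands $\wedge^kh^1$ with $k\leq9$ in the relative motive of $\cE^m$. The summand $\wedge^{11}h^1$ has no Chow groups. Indeed, simultaneous inversion acts on it by $-1$, yet is isomorphic to the identity of the stack $\cE^{11}$.

By Lemma~\ref{signpart}, the summand $\wedge^{10}h^1$ contributes the sign part of $\CH(\cE^{10}\times T)$. The complement of $\M_{1,11}$ in $\cE^{10}$ is a union of fixed loci of transpositions. So this group is the sign part of $\CH(\M_{1,11}\times T)$, which is the image of $\varepsilon\CH(\Mb_{1,11}\times T)$.

In genus two, the universal curve has relative motive $\one\oplus h^1\oplus\LL$, where $h^1$ is anti-invariant under the hyperelliptic involution. As above, $(h^1)^{\otimes11}$ has no Chow groups. The other summands of the eleventh fiber power come from lower fiber powers, which have the CKgP.
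\end{proof}

\begin{thm}\label{decomposition}
Over any algebraically closed field, $h(\Mb_{g,n})$ is a direct sum of motives $\LL^a$ and $S\otimes\LL^b$.
\end{thm}
\begin{proof}
We first work over $\C$. Each stratum of $\Mb_{g,n}$ is a finite quotient of a product $\prod\M_{g_v,n_v}$ with $\sum(2g_v-2+n_v)\leq13$. Every factor has the CKgP, except for at most one with $g_v=1$ and $n_v\geq11$. If $n_v\leq12$, this factor is open in $\cE^{n_v-1}$. If $n_v=13$, then $v$ is the only vertex, and it has a loop because $g\geq2$. The stratum is then a finite image of $[\M_{1,13}/\fS_2]$, which is open in a $\bP^1$-bundle over $\cE^{11}$.

So $\Mb_{g,n}$ is generated by $\{\one,S\}$, and its motive is a summand of a sum of twists of $\one$ and $S$. The Hodge structure of $S$ is simple, so the homological endomorphisms of $S$ form a division algebra. Hence, modulo homological equivalence, our summand is itself a sum of twists of $\one$ and $S$. This isomorphism lifts by Theorem~\ref{relation} and (K2). Finally, it specializes from $\C$ to $\overline\Q$, and from there to $\overline\F_p$.
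\end{proof}

\begin{cor}\label{cycles}
Parts (2) and (3) of Theorem~\ref{applications} hold.
\end{cor}
\begin{proof}
A numerically trivial cycle has no component in the Tate summands. It is therefore a morphism from an even motive to an odd one, and (K3) applies.

The odd cohomology of $\Mb_{1,11}$ is that of $S$ \cite{Get}, so the complement of $S$ in its motive is Tate. Hence zero-cycles $z,z'$ of degree zero lie in $\CH^{11}(S)$. Then $z\times z'+z'\times z$ lies in $\CH^{22}(\Sym^2S)=\CH^{22}(\LL^{11})=0$.
\end{proof}

The proof of the next corollary follows Soul\'e \cite{Sou} and Kahn \cite{Kah}. Write $\Delta=\sum\tau(m)q^m$.

\begin{cor}\label{finitefields}
Work over $\overline\F_p$. Let $Y$ be one of the stacks $\Mb_{g,n}$ above or, if $\tau(p)\neq0$, any product of them. Then the cycle class map identifies $\CH^i(Y)\otimes\Q_\ell$ with the space of Tate classes, and $\CH^i(Y,j)=0$ for $j>0$. For $Y=\Mb_{g,n}$, all classes of even degree are Tate classes.
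\end{cor}
\begin{proof}
Let $\mathrm{Fr}$ be the Frobenius of $S$ over $\F_p$. By (K2), $\mathrm{Fr}^2-\tau(p)\mathrm{Fr}+p^{11}$ is nilpotent. The roots $\alpha,\overline\alpha$ of this polynomial are distinct and have absolute value $p^{11/2}$. With coefficients in $\Q(\alpha)$, we get $S=S_\alpha\oplus S_{\overline\alpha}$. The motive $S_\alpha\otimes S_{\overline\alpha}$ is a nonzero summand of $\Sym^2S$, so it is $\LL^{11}$. Thus $h(Y)$ is a sum of twists of $\one$, $S_\alpha^{\otimes r}$, and $S_{\overline\alpha}^{\otimes r}$ with $r\geq1$. For $Y=\Mb_{g,n}$, only $r=1$ occurs.

The assertions hold for $\one$, since the higher $K$-groups of finite fields are finite \cite{Qui}. Over $\F_{p^e}$, the operator $\mathrm{Fr}^e$ acts on $\CH^i(S_\alpha^{\otimes r},j)$ as $p^{ei}$, while $\mathrm{Fr}^e-\alpha^{re}$ is nilpotent. So if $\alpha^{re}$ is never a power of $p$, then $S_\alpha^{\otimes r}$ has no Tate classes, and its groups $\CH^i(-,j)$ vanish for all $j\geq 0$. The same applies to $\overline\alpha$.

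For $r=1$, this condition holds by absolute values. For general $r$, it holds unless $\alpha/\overline\alpha$ is a root of unity, which would force $\tau(p)^2/p^{11}\in\{0,1,2,3,4\}$. As $\tau(2)=-24$ and $\tau(3)=252$, this happens only if $\tau(p)=0$.
\end{proof}

\section{Proof of Proposition~\ref{conic}}\label{secconic}
We keep the notation of the proposition. Fix a set $\Pi\subseteq\bP^1$ that consists of $\infty$ and two finite points and contains the roots of $fuE$. Put $b=\beta u^2E$. When we work on $\bP^1$, we regard $a$ as an element of $P_3$ and $b$ as an element of $P_{n+1}$. Let $\Sigma$ be the variety of triples
\[(a,\beta,y_0)\in\Lambda\times\Gm\times\C[x]/(u),\qquad y_0^2\equiv a\pmod u.\]

Stratify $\Lambda$ by the orders of $a$ at the points of $\Pi$. Let $\Lambda^+$ be the finite cover of a stratum obtained by adjoining square roots of the leading coefficients of $a$ at these three points. For the stratum $\{0\}$, we adjoin nothing.

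On a nonzero stratum, $a$ is a fixed form times an element of some $P_j$ that does not vanish on $\Pi$. We are adjoining square roots of three values of this element. So $\Lambda^+$ is open in an affine space if $j\geq2$, is open in the cone over a smooth conic if $j=1$, and is a union of copies of $\Gm$ if $j=0$. In all cases, it has the CKgP.

Call a morphism \emph{elementary} if its source has a stratification in which each stratum is obtained from the target by a sequence of affine bundles and open immersions. Elementary morphisms are stable under composition and base change, and the CKgP passes from the target to the source.

We will use the following observation. Let $\varpi$ be a local coordinate, let $\epsilon\in\{0,1\}$, and consider
\begin{equation}\label{sqrt}
\varpi^\epsilon Y^2\equiv\Theta\pmod{\varpi^e},
\end{equation}
where $\Theta$ varies with constant order. If $\Theta\equiv0$, the solutions form a fixed linear space. Otherwise there are none, or they form an affine bundle over the double cover given by the square root of the leading coefficient of $\Theta$. In particular, the choice of $y_0$ is elementary over $\Lambda^+\times\Gm$.

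\begin{lemma}\label{jets}
For $j\geq0$, let $J_j$ be the variety parameterizing a point of $\Sigma$, a form $v\in\bP(P_j)$, and elements $w\in R_{n-2}(v)$ and $Y\in R_{n-1}(v)$ with
\[zY^2=w(aw+b).\]
Then $J_j$ has the CKgP.
\end{lemma}
\begin{proof}
Pass to $\Lambda^+$. Fix the multiplicities of $v$ at the points of $\Pi$ and at its other roots, and order those other roots. The resulting variety of triples $(a,\beta,v)$ has the CKgP. It suffices to show that the choice of $(w,Y)$ at each root $r$ of $v$ is elementary over it. Let $e$ be the multiplicity of $r$.

Suppose $r\notin\Pi$, so that $b(r)\neq0$. The curves $Y^2=w(aw+b)$ form a smooth family near $r$. So the solutions modulo $\varpi^e$ form an iterated affine bundle over the solutions modulo $\varpi$. The latter consist of the point $w=Y=0$ and the set $w\neq0$. This set is parameterized by $\sigma=Y/w$ with $\sigma^2\neq a(r)$, through $w=b(r)/(\sigma^2-a(r))$.

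Suppose $r\in\Pi$. Then $\nu=\ord_ra$ and $\ord_rb$ are constant on the base, where $\nu=\infty$ if $a=0$. Stratify by
\[i=\min(\ord_rw,e),\qquad k=\min(\ord_r(aw+b),e-i).\]
The conditions $\varpi^i\mid w$ and $\varpi^k\mid aw+b$ are affine-linear in $w$, and their rank and solvability depend only on these orders. So $w$ varies in an open subset of an affine bundle. If $i+k=e$, we are done by \eqref{sqrt}.

If $i+k<e$, it remains to extract a square root $s$ of $c_1c_2$, where $c_1$ and $c_2$ are the leading coefficients of $w$ and $aw+b$. There are three cases.
\begin{itemize}
\item If $i+\nu>k$, then $c_2$ is a unit on the base and $c_1$ is a fiber coordinate. We use $s$ as a coordinate in its place.
\item If $i+\nu<k$, the same holds with $c_1$ and $c_2$ exchanged.
\item If $i+\nu=k$, then $c_1$ is a fiber coordinate and $c_2=a_\nu c_1+b_k$, where subscripts denote Taylor coefficients. The function $b_k$ is zero or a unit. If it is zero, then $s=\pm\sqrt{a_\nu}\,c_1$, and the cover splits over $\Lambda^+$. If it is a unit, we use the coordinate $\sigma=s/c_1$, for which $c_1=b_k/(\sigma^2-a_\nu)$.\qedhere
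\end{itemize}
\end{proof}

\begin{lemma}\label{squares}
Let $\mathcal R$ be the variety parameterizing a point of $\Sigma$, a nonzero polynomial $W$ of degree at most $n-2$, and a polynomial $Y$ with $Y^2=W(aW+b)$. Then $\mathcal R$ has the CKgP.
\end{lemma}
\begin{proof}
Write $Y/W=\theta/\psi$ in lowest terms. Then $W(\theta^2-a\psi^2)=b\psi^2$, so $\psi^2\mid W$. After rescaling $(\theta,\psi)$, we have $W=\kappa\psi^2$ and $Y=\kappa\theta\psi$, where $\kappa$ is one of the finitely many monic divisors of $u^2E$. Put $b_1=u^2E/\kappa$, which has degree at most $4$. Let $\mathcal R_\kappa$ be the variety of tuples $(a,y_0,\theta,\psi)$ with $a\in\Lambda$, $y_0^2\equiv a\pmod u$, and
\[\theta^2-a\psi^2\in\C^\times b_1,\qquad\psi\neq0,\qquad\deg(\kappa\psi^2)\leq n-2.\]
Here we no longer ask that $\theta$ and $\psi$ be coprime. The map $\coprod\mathcal R_\kappa\to\mathcal R$ is finite and surjective. We split $\mathcal R_\kappa$ into three parts.

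\emph{The polynomial $a$ has degree $3$.} The degrees of $\theta^2$ and $a\psi^2$ cannot be equal, so $\psi$ is constant and $\deg\theta\leq2$. After a double cover and a rescaling, which split off two factors of $\Gm$, we have $\psi=1$ and $a=\theta^2-b_1$. The condition $a\in\Lambda$ confines the coefficient of $x^2$ in $\theta$, and the values of $\theta$ at the roots of $f$, to finite sets. Since $\deg(fu)\leq2$, these linear functions of $\theta$ are independent of one another and of $\theta\bmod u$.

The remaining condition is $(\theta-y_0)(\theta+y_0)\equiv b_1\pmod u$. Once we fix $\gcd(\theta-y_0,u)$, the first factor varies in an open subset of a linear space. The second factor then has no solutions or varies in an affine bundle over it.

\emph{The polynomial $a$ is squarefree of degree $1$ or $2$.} We work over an open subset of $\Lambda^+$, and we may ignore $y_0$. The curve $y^2=a$ completes to a smooth rational curve, and its points over $\Pi$ form disjoint sections. The pair $(\theta,\psi)$ is the same as the regular function $\zeta=\theta+\psi y$ on the affine curve. The condition on its norm says that its divisor lies over $\Pi$ and pushes forward to that of $b_1$ on $\bA^1$. The degree bound leaves finitely many divisors. For each of them, the functions $\zeta$ form a $\Gm$-torsor over the base.

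It remains to check that the degree bound depends only on the divisor. Suppose $\deg a=2$ and $\zeta$ has different pole orders at the two points over $\infty$. Then $\deg\psi$ is one less than the larger order. In all other cases $2\deg\psi\leq\deg b_1$. Then $\deg(\kappa\psi^2)\leq4\leq n-2$, and the bound is automatic.

\emph{We have $a=\alpha^2$ with $\deg\alpha\leq1$.} We use $\alpha$ as the variable. It ranges over a linear space of dimension at most $2$. We have $\theta\pm\alpha\psi=\mu_\pm b_\pm$, where $\mu_\pm\neq0$ and $b_1=b_+b_-$ is one of finitely many factorizations up to scalars. These equations and the degree bound are linear in $(\theta,\psi,\mu_+,\mu_-)$.

Their rank and the orders of $\alpha$ along $\Pi$ are unchanged by scaling $\alpha$. So they are constant on the strata of a stratification by the origin, finitely many punctured lines, and the complement. Over each stratum, we have an open subset of a vector bundle, and the choice of $y_0$ is elementary by \eqref{sqrt}.
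\end{proof}

The last step is the classical reduction of a divisor on a hyperelliptic curve, in the polynomial coordinates of Jacobi and Mumford.

\begin{proof}[Proof of Proposition~\ref{conic}]
Write $y=y_0+uy_1$, with $\deg y_0<\deg u$ and $y_1\in\C[x]/(v)$. Then $y_0^2-a=ua_1$ for a polynomial $a_1$, and the remaining condition is
\begin{equation}\label{quadratic}
W(uy_1^2+2y_0y_1+a_1)\equiv\beta uE\pmod v.
\end{equation}
Stratify by $e=\gcd(v,u,y_0,a_1)$, which is one of the finitely many monic divisors of $u$. Dividing by $e$ turns \eqref{quadratic} into the same congruence for $u/e$, $y_0/e$, $a/e^2$, and $v/e$, with $\delta$ lowered by $2\deg e$. The rest of $y_1$ is free. So we may assume that $e=1$, provided we allow $v$ to have any degree $j\leq n$.

The three coefficients of the quadratic \eqref{quadratic} in $y_1$ now have no common zero on $V(v)$. Its zero scheme in $\bP^1\times V(v)$ is therefore the double cover defined by its discriminant. So the substitution $Y=W(y_0+uy_1)$ is an open immersion of our variety into the variety $V_j$ defined over $\Sigma$ by
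\[Y^2\equiv W(aW+b)\pmod v,\]
where $v$ is monic of degree $j$, $\deg W\leq n-2$, and $Y\in\C[x]/(v)$. We keep the condition $W\neq0$.

If $j\leq n-1$, then $W$ can take any value modulo $v$. So $V_j$ is open in an affine bundle over $J_j$, and Lemma~\ref{jets} applies.

If $j=n$, represent $Y$ by a polynomial of degree at most $n-1$. Up to a factor of $\Gm$, the variety $V_n$ is then open in the variety
\[zY^2-W(aW+b)=vv',\qquad W\in P_{n-2}\setminus0,\quad Y,v'\in P_{n-1},\quad v\in P_n.\]
The part $v'=0$ is $\mathcal R\times P_n$, which has the CKgP by Lemma~\ref{squares}. On the part $v'\neq0$, the form $v$ is determined by the other variables, and the only condition is the congruence modulo $v'$. Since $v'$ has degree $n-1$, the pair $(W,Y)$ can take any value modulo $v'$. So this part is open in an affine bundle over a $\Gm$-torsor over $J_{n-1}$, and it has the CKgP by Lemma~\ref{jets}.
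\end{proof}

\begin{thebibliography}{CKP+26}
\bibitem[BS23]{BS} Y. Bae and J. Schmitt, \emph{Chow rings of stacks of prestable curves II}, J. Reine Angew. Math. 800 (2023).
\bibitem[Bel98]{Bel} P. Belorousski, \emph{Chow rings of moduli spaces of pointed elliptic curves}, Ph.D. thesis, University of Chicago, 1998.
\bibitem[BS83]{BlS} S. Bloch and V. Srinivas, \emph{Remarks on correspondences and algebraic cycles}, Amer. J. Math. 105 (1983).
\bibitem[CKP+26]{CKPPPS} S. Canning, B. Kong, R. Pandharipande, D. Petersen, A. Pixton, and J. Schmitt, \emph{A new tautological relation on $\Mb_{2,14}$ in cohomology}, arXiv:2611.17536.
\bibitem[CL22]{CL} S. Canning and H. Larson, \emph{On the Chow and cohomology rings of moduli spaces of stable curves}, arXiv:2208.02357.
\bibitem[CLP23]{CLP} S. Canning, H. Larson, and S. Payne, \emph{Extensions of tautological rings and motivic structures in the cohomology of $\Mb_{g,n}$}, arXiv:2307.08830.
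\bibitem[CF05]{CF} C. Consani and C. Faber, \emph{On the cusp form motives in genus 1 and level 1}, arXiv:math/0504418.
\bibitem[FF26]{FF} S. Floccari and L. Fu, \emph{The hyper-Kummer construction}, arXiv:2607.07528.
\bibitem[Get98]{Get} E. Getzler, \emph{The semi-classical approximation for modular operads}, Comm. Math. Phys. 194 (1998).
\bibitem[Ino78]{Ino} H. Inose, \emph{Defining equations of singular K3 surfaces and a notion of isogeny}, Proceedings of the International Symposium on Algebraic Geometry (Kyoto, 1977), 1978.
\bibitem[Kah03]{Kah} B. Kahn, \emph{\'Equivalences rationnelle et num\'erique sur certaines vari\'et\'es de type ab\'elien sur un corps fini}, Ann. Sci. \'Ecole Norm. Sup. 36 (2003).
\bibitem[KMP07]{KMP} B. Kahn, J. Murre, and C. Pedrini, \emph{On the transcendental part of the motive of a surface}, Algebraic cycles and motives, Vol. 2, Cambridge University Press, 2007.
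\bibitem[KKMS73]{KKMS} G. Kempf, F. Knudsen, D. Mumford, and B. Saint-Donat, \emph{Toroidal embeddings I}, Lecture Notes in Math. 339, Springer, 1973.
\bibitem[Kim05]{Kim} S.-I. Kimura, \emph{Chow groups are finite dimensional, in some sense}, Math. Ann. 331 (2005), 173--201.
\bibitem[K\"un94]{Kun} K. K\"unnemann, \emph{On the Chow motive of an abelian scheme}, Motives, Proc. Sympos. Pure Math. 55, 1994.
\bibitem[KU16]{KU} M. Kuwata and K. Utsumi, \emph{Mordell--Weil lattice of Inose's elliptic K3 surface arising from the product of 3-isogenous elliptic curves}, arXiv:1609.05312.
\bibitem[New25]{New} W. C. Newman, \emph{The first higher Chow groups of $\M_{1,n}$ for $n\leq4$}, arXiv preprint, 2025.
\bibitem[Qui72]{Qui} D. Quillen, \emph{On the cohomology and $K$-theory of the general linear groups over a finite field}, Ann. of Math. 96 (1972).
\bibitem[Sch90]{Sch} A. J. Scholl, \emph{Motives for modular forms}, Invent. Math. 100 (1990).
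\bibitem[Ser72]{Ser} J.-P. Serre, \emph{Congruences et formes modulaires (d'apr\`es H. P. F. Swinnerton-Dyer)}, S\'eminaire Bourbaki, Exp. 416, 1972.
\bibitem[Shi06]{Shi} T. Shioda, \emph{Kummer sandwich theorem of certain elliptic K3 surfaces}, Proc. Japan Acad. Ser. A 82 (2006).
\bibitem[Sou84]{Sou} C. Soul\'e, \emph{Groupes de Chow et $K$-th\'eorie de vari\'et\'es sur un corps fini}, Math. Ann. 268 (1984).
\bibitem[Ter88]{Ter} T. Terasoma, \emph{Complete intersections of hypersurfaces: the Fermat case and the quadric case}, Japan. J. Math. 14 (1988).
\bibitem[To\"e00]{Toe} B. To\"en, \emph{On motives for Deligne--Mumford stacks}, Internat. Math. Res. Notices (2000).
\bibitem[Voi96]{Voi1} C. Voisin, \emph{Remarks on zero-cycles of self-products of varieties}, Moduli of vector bundles, Dekker, 1996.
\bibitem[Voi13]{Voi2} C. Voisin, \emph{The generalized Hodge and Bloch conjectures are equivalent for general complete intersections}, Ann. Sci. \'Ecole Norm. Sup. 46 (2013).
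\end{thebibliography}

\end{document}
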